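\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Billiard Propagation and the Geometric Control Condition for the Fractional Laplacian in a Bounded Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

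\begin{abstract}
We study high-frequency waves for the fractional Laplacian $(-\Delta)^s$, $0<s<1$, in a smooth bounded domain of $\R^n$, with zero values prescribed in the whole exterior. We prove that their energy travels along generalized billiard trajectories, including those tangent to the boundary. As a consequence, the geometric control condition of Bardos, Lebeau and Rauch implies exact controllability of the fractional Schr\"odinger equation in any time when $s>1/2$, and in the geometric control time when $s=1/2$. In the latter case the condition is also essentially necessary. For every $s$ we obtain a resolvent estimate under the same condition, and quantum ergodicity for piecewise smooth ergodic billiards. The proof splits the fundamental solution of the fractional Helmholtz operator into a classical Helmholtz part and a positive remainder. This replaces the nonlocal problem by a local variational system, in which the remainder carries no energy in the limit.
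\end{abstract}

\section{Introduction}
At high frequency, a wave confined to a bounded region follows billiard trajectories. For the Dirichlet Laplacian this is a theorem of Melrose and Sj\"ostrand \cite{MS}. Such propagation results underlie the control theory of Bardos, Lebeau and Rauch \cite{BLR} and quantum ergodicity for billiards \cite{GL,ZZ}. Here we ask what remains of this picture for the fractional Laplacian. A solution is then required to vanish in the entire exterior, and there is no local boundary condition from which to read off a law of reflection.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set with smooth boundary, let $0<s<1$, and put
$$\widetilde H^s(\Omega)=\{u\in H^s(\R^n):u=0\text{ a.e. outside }\Omega\}.$$
The \emph{restricted fractional Laplacian} $A$ is the self-adjoint operator in $L^2(\Omega)$ defined by the form $\|(-\Delta)^{s/2}u\|^2_{L^2(\R^n)}$ on $\widetilde H^s(\Omega)$. It has compact resolvent. It is different from the $s$-th power of the Dirichlet Laplacian, so the spectral theorem does not transfer the classical results to it. Given a nonempty relatively open set $\omega\subset\Ob$, we consider
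\begin{equation}\label{control}
i\partial_tu=Au+1_\omega F\quad\text{in }(0,T)\times\Omega .
\end{equation}
This equation is \emph{exactly controllable} in time $T$ if any state in $L^2(\Omega)$ can be steered to any other by some $F\in L^2((0,T)\times\omega)$. By duality, this is equivalent to the inequality
\begin{equation}\label{obs}
\|u\|^2_{L^2(\Omega)}\le C\int_0^T\|e^{-itA}u\|^2_{L^2(\omega)}\,dt,\qquad u\in L^2(\Omega).
\end{equation}
The \emph{geometric control condition} (GCC) in time $T$ asks that every generalized billiard trajectory of length $T$ meet $\omega$. For the Laplacian it is sufficient and essentially necessary for control of the wave equation \cite{BLR,BG}, and sufficient for control of the Schr\"odinger equation in any time \cite{Lebeau}. Our main question is whether the same condition governs \eqref{control}.

The closest earlier result is due to Biccari \cite{Biccari}. Using multipliers and the Pohozaev identity of Ros-Oton and Serra \cite{RS}, he proved controllability in $C^{1,1}$ domains from neighborhoods of the boundary of the kind required by the multiplier method. His result holds in any time for $s>1/2$ and in large time for $s=1/2$. He also showed that controllability fails on an interval for $s<1/2$. Biccari and Aceves \cite{BA} constructed solutions concentrated on rays, and Maci\`a \cite{Macia} proved that GCC suffices for $s>1/2$ on closed manifolds. Ivrii \cite{Ivrii} studied propagation near the boundary in order to obtain two-term spectral asymptotics for $A$. For that purpose, trajectories tangent to the boundary may be discarded as a null set. In control they may not. To our knowledge, the sufficiency of GCC for \eqref{control} has remained open.

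We answer this question in Theorem \ref{main}. If $\omega$ satisfies GCC in time $T_0$, then \eqref{control} is exactly controllable in every time for $s>1/2$, and in time $T_0$ for $s=1/2$. For $s=1/2$ there is a converse, with $\overline\omega$ in place of $\omega$. In a disc, for example, an arbitrarily thin neighborhood of one closed radius is a control region, although it contains only a short arc of the boundary. For all $0<s<1$ we also prove that GCC gives a resolvent estimate (Theorem \ref{resolvent}), and that ergodicity of the billiard gives equidistribution of almost all eigenfunctions (Theorem \ref{QE}).

The starting point is the work of Zilberberg, Cakoni and Vogelius \cite{ZCV} on the fractional Helmholtz equation in the whole space. By contour integration they write the outgoing fundamental solution of $(-\Delta)^s-k^{2s}$ as a multiple of the classical Helmholtz one plus a remainder. They deduce that the radiation condition at infinity is the classical one. We use the same splitting at the boundary of $\Omega$. The remainder is a superposition of Yukawa kernels with a positive weight, a fact that also underlies Kwa\'snicki's analysis on the half-line \cite{Kw}. This turns the equation for $A$ into a local system with a pointwise constraint, which we can test by deforming the domain. Deformations were used for fractional Pohozaev identities in \cite{RS,DFW}. Ours are one-sided and are microlocalized by translations along the boundary. They require no information on the boundary regularity of solutions.

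The remaining sections are arranged as follows. Section \ref{s2} constructs the local system and shows that the remainder is negligible. Section \ref{s3} derives a reflection inequality for semiclassical measures and proves the propagation theorem. The passage from an equation for a measure to trajectories follows the strategy of \cite{GL,BL,BDL} for local operators. Section \ref{s4} contains the applications. Two lemmas about trajectories, which do not involve $A$, are proved in the Appendices.

\section{The Helmholtz Part of a Quasimode}\label{s2}
We first fix notation. Functions on $\Omega$ are extended by zero, and $\|\cdot\|$ is the norm of $L^2(\R^n)$. For $0<h\le1$ we put $P=-h^2\Delta$ and $\|u\|_\sigma=\|(1+P)^{\sigma/2}u\|$. Constants never depend on $h$.

The inner unit normal is $\nu$. The smooth function $d$ is the signed distance near $\partial\Omega$; it is positive in $\Omega$, negative outside $\Ob$ and constant near infinity. The cutoff $0\le\psi\le1$ equals $1$ near $\partial\Omega$ and is supported where $d$ is the signed distance. We fix a real $\chi\in C_c^\infty(\R^n)$ equal to $1$ for $|\xi|\le2$, and write $\chi_M=\chi(hD/M)$. Finally, $\eta\in C^\infty(\R)$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

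\begin{definition}
A \emph{quasimode} is a sequence $u=u_h\in D(A)$, $h\to0$, such that
$$\|u\|=1,\qquad (h^{2s}A-1)u=hf,\qquad \|f\|\le C .$$
\end{definition}
\noindent
For a quasimode we define $g=(P^s-1)u$ on all of $\R^n$. Then
\begin{equation}\label{weak}
\langle g,v\rangle=h\langle f,v\rangle\qquad\text{for all }v\in\widetilde H^s(\Omega).
\end{equation}
The choice $v=u$ gives $\|u\|_s\le C$, and hence $\|g\|_{-s}\le C$.

\subsection{Splitting of the fundamental solution}
The next identity is the decomposition of \cite[Section 2]{ZCV}, written for the symbol.

\begin{lemma}\label{split}
For $\zeta\ge0$, $\zeta\neq1$,
\begin{equation}\label{symbol}
\frac1{\zeta^s-1}=\frac1{s(\zeta-1)}+R(\zeta),\qquad R(\zeta)=\int_0^\infty\frac{\rho(\tau)}{\zeta+\tau}\,d\tau,
\end{equation}
where
$$\rho(\tau)=\frac{\sin\pi s}{\pi}\,\frac{\tau^s}{\tau^{2s}-2\tau^s\cos\pi s+1}\asymp\min(\tau^s,\tau^{-s}).$$
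We have $R(\zeta)\asymp(1+\zeta)^{-s}$ and $m(\zeta):=\frac{\zeta^s-1}{s(\zeta-1)}\asymp(1+\zeta)^{s-1}$. The operator $m(P)$ is convolution with $h^{-n}K(\cdot/h)$ for some $K\in L^1(\R^n)$.
\end{lemma}
\begin{proof}
The function $(\zeta^s-1)^{-1}-(s(\zeta-1))^{-1}$ is holomorphic off $(-\infty,0]$, bounded near $0$, and $O(|\zeta|^{-s})$ at infinity. Its imaginary part at $-\tau+i0$ is $-\pi\rho(\tau)$. Cauchy's formula on a keyhole contour gives \eqref{symbol}. Thus $R$ is positive and continuous on $[0,\infty)$, and $\zeta^sR(\zeta)\to1$ at infinity. The bound for $m$ is clear. The same contour gives
$$m(\zeta)=\frac{\sin\pi s}{\pi s}\int_0^\infty\frac{\tau^s\,d\tau}{(1+\tau)(\zeta+\tau)} .$$
The kernel of $(-\Delta+\tau)^{-1}$ has $L^1$ norm $1/\tau$, so $K\in L^1$.
\end{proof}
\noindent
We call $w=m(P)u$ the \emph{Helmholtz part} of $u$, and we put $v_\tau=(P+\tau)^{-1}g$ for $\tau>0$. By Lemma \ref{split},
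\begin{equation}\label{system}
u=w+R(P)g=w+\int_0^\infty v_\tau\,\rho(\tau)\,d\tau,\qquad s(P-1)w=g,\qquad (P+\tau)v_\tau=g .
\end{equation}

\subsection{An equivalent local system}
Write $e_\tau(y,z)=h^2\nabla y\cdot\nabla\bar z+\tau y\bar z$ and $q_\tau(y,z)=\int_{\R^n} e_\tau(y,z)\,dx$. Let $\Hs$ be the Hilbert space of families $\bz=(z,(z_\tau)_{\tau>0})$ with norm
$$\|\bz\|_\Hs^2=\|z\|_1^2+N(\bz)^2,\qquad N(\bz)^2=\int_0^\infty q_\tau(z_\tau,z_\tau)\,\rho\,d\tau .$$
On $\Hs$ we define
$$\Sigma\bz=z+\int_0^\infty z_\tau\,\rho\,d\tau,\qquad Q(\by,\bz)=s\,q_{-1}(y,z)+\int_0^\infty q_\tau(y_\tau,z_\tau)\,\rho\,d\tau .$$
The integral in $\Sigma\bz$ converges absolutely in $L^2$, because $\int\rho/\tau\,d\tau<\infty$. We call $\bz$ \emph{admissible} if $\Sigma\bz=0$ a.e. outside $\Omega$.

\begin{lemma}\label{local}
We have $\|\Sigma\bz\|_s\le C\|\bz\|_\Hs$. The family $\bu=(w,(v_\tau))$ is admissible and bounded in $\Hs$, and
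$$N(\bu)^2=\langle g,R(P)g\rangle\asymp\|g\|_{-s}^2,\qquad Q(\bu,\bz)=\langle g,\Sigma\bz\rangle\quad\text{for all }\bz\in\Hs .$$
In particular, $Q(\bu,\bz)=h\langle f,\Sigma\bz\rangle$ for admissible $\bz$.
\end{lemma}
\begin{proof}
With $\zeta=|h\xi|^2$, the Cauchy--Schwarz inequality gives
$$\Big|\int_0^\infty\hat z_\tau(\xi)\,\rho\,d\tau\Big|^2\le R(\zeta)\int_0^\infty(\zeta+\tau)|\hat z_\tau(\xi)|^2\rho\,d\tau .$$
This proves the first bound. By \eqref{system}, $s\,q_{-1}(w,z)=\langle g,z\rangle$ and $q_\tau(v_\tau,z_\tau)=\langle g,z_\tau\rangle$. Integration against $\rho$ gives both identities. Lastly, $\|w\|_1\le\|w\|_{2-s}\le C\|u\|_s$.
\end{proof}

\subsection{Deformations of the domain}
All vector fields below are real, smooth and compactly supported. A field $X$ is \emph{tangent} if $X\cdot\nu=0$ on $\partial\Omega$. Let $T^X_t$ denote composition with the flow of $X$ at time $t$. It acts on each component of $\Hs$ and commutes with $\Sigma$. It preserves admissibility for all $t$ if $X$ is tangent. It does so for $t\ge0$ if $X\cdot\nu\le0$, since the forward flow then maps $\R^n\setminus\Omega$ into itself.

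A change of variables shows that, for $|t|\le1$,
\begin{equation}\label{deform}
Q(T_t^X\by,T_t^X\bz)=Q(\by,\bz)+t\,Q_X(\by,\bz)+O(t^2)\|\by\|_\Hs\|\bz\|_\Hs .
\end{equation}
Here $Q_X$ is obtained from $Q$ by replacing each density $e_\tau(y,z)$, including $e_{-1}$, with
$$h^2(DX+DX^{T})\nabla y\cdot\nabla\bar z-(\dv X)\,e_\tau(y,z).$$
The operators $T^X_t$ and the form $Q_X$ are bounded on $\Hs$ uniformly in $h$. The next lemma says that moving a solution into the domain cannot lower its energy to first order.

\begin{lemma}\label{onesided}
Let $Y\cdot\nu\le0$ on $\partial\Omega$. Let $\by$ be admissible, and suppose that, uniformly over admissible $\bz$,
$$Q(\by,\bz)=h\langle F,\Sigma\bz\rangle+h\langle F',z\rangle+o(h)\|\bz\|_\Hs ,$$
where $\|\by\|_\Hs,\|F\|,\|F'\|\le C_0$. Then for every $M\ge1$
\begin{multline*}
\liminf_{h\to0}\Big[Q_Y(\by,\by)-2\re\langle\chi_MF,hY\cdot\nabla\Sigma\by\rangle-2\re\langle\chi_MF',hY\cdot\nabla y\rangle\Big]\\
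\ge-C(1+\sup|Y|^2)M^{-s},
\end{multline*}
where $C$ does not depend on $Y$ or $M$.
\end{lemma}
\begin{proof}
Put $t=M^{-s}h^2$ and $\bz=T_t^Y\by-\by$. This is admissible, and by \eqref{deform}
\begin{equation}\label{expand}
t\,Q_Y(\by,\by)+O(t^2)=2\re Q(\by,\bz)+Q(\bz,\bz).
\end{equation}
For small $h$ we have $\|z\|\le2t\sup|Y|\,\|\nabla y\|$, and $(t/h)^2=tM^{-s}$. Therefore
$$Q(\bz,\bz)\ge s\|\bz\|_\Hs^2-2s\|z\|^2\ge s\|\bz\|_\Hs^2-C\sup|Y|^2\,tM^{-s}.$$
Since $\|(1-\chi_M)F\|_{-s}\le CM^{-s}$, and likewise for $F'$, for small $h$ we also have
$$2\re Q(\by,\bz)\ge2h\re\langle\chi_MF,\Sigma\bz\rangle+2h\re\langle\chi_MF',z\rangle-ChM^{-s}\|\bz\|_\Hs .$$
Here $ChM^{-s}\|\bz\|_\Hs\le s\|\bz\|_\Hs^2+CtM^{-s}$. Finally we expand in $t$, letting the derivatives fall on $\chi_MF$. For fixed $M$ and $Y$ this gives
$$h\langle\chi_MF,\Sigma\bz\rangle=t\langle\chi_MF,hY\cdot\nabla\Sigma\by\rangle+O(t^2/h),$$
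and similarly for $F'$. Insert these estimates in \eqref{expand} and divide by $t$.
\end{proof}

\subsection{The remainder is negligible}
\begin{proposition}\label{small}
Every quasimode satisfies $\|g\|_{-s}\to0$. Moreover, for small $\epsilon>0$,
\begin{equation}\label{layer}
\limsup_{h\to0}\int_{|d|<\epsilon}|h\nabla d\cdot\nabla w|^2\,dx\le C\epsilon^{s/2}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1.} We show that, for real $\varphi\in C_c^\infty(\R^n)$,
$$E(\varphi):=\int\varphi\Big[s\,e_{-1}(w,w)+\int_0^\infty e_\tau(v_\tau,v_\tau)\rho\,d\tau\Big]dx\longrightarrow0 .$$
Let $R_h(\zeta)=\int_0^h\rho(\tau)(\zeta+\tau)^{-1}d\tau$. Since $\zeta+\tau\ge\tau(1+\zeta)$ for $\tau\le1$, we have $R_h(\zeta)\le Ch^s(1+\zeta)^{-1}$. So the range $\tau<h$ contributes $O(h^s)$ to $E(\varphi)$.

Take $\bz=(\varphi w,(1_{\tau>h}\varphi v_\tau))$. Then $\Sigma\bz=\varphi u-\varphi R_h(P)g$, and Lemma \ref{local} and \eqref{weak} give
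$$Q(\bu,\bz)=h\langle f,\varphi u\rangle-\langle g,\varphi R_h(P)g\rangle=O(h^s).$$
The terms of $Q(\bu,\bz)$ in which a derivative falls on $\varphi$ are bounded by
$$Ch\|w\|_1^2+Ch\int_h^\infty\|h\nabla v_\tau\|\,\|v_\tau\|\,\rho\,d\tau\le Ch^{1/2}.$$
The other terms add up to $E(\varphi)+O(h^s)$. This proves the claim.

\emph{Step 2.} Apply Lemma \ref{onesided} with $\by=\bu$, $F=f$, $F'=0$ and the tangent field
$$Y=-\epsilon\arctan(d/\epsilon)\,\psi\nabla d .$$
Integration by parts gives $\limsup|\langle\chi_Mf,hY\cdot\nabla u\rangle|\le CM\epsilon$. With $M=\epsilon^{-1/2}$ we obtain $\liminf Q_Y(\bu,\bu)\ge-C\epsilon^{s/2}$. On the other hand, $DY=-\psi(1+d^2/\epsilon^2)^{-1}\nabla d\otimes\nabla d+O(\epsilon)$, so
\begin{multline*}
Q_Y(\bu,\bu)=-2\int\frac{\psi}{1+d^2/\epsilon^2}\Big[s|h\nabla d\cdot\nabla w|^2+\int_0^\infty|h\nabla d\cdot\nabla v_\tau|^2\rho\,d\tau\Big]dx\\
-E(\dv Y)+O(\epsilon).
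\end{multline*}
Because $\rho>0$, we may drop the terms containing $v_\tau$. By Step 1, this proves \eqref{layer}.

\emph{Step 3.} Fix $\Lambda\ge2$. Since $w=m(P)u$ and $u$ vanishes outside $\Omega$, for small $h$
$$\|w\|_{L^2(d<-\Lambda h)}\le\int_{|x|>\Lambda}|K|\,dx .$$
Integration along the normals to $\partial\Omega$ gives
$$\|w\|^2_{L^2(|d|\le\Lambda h)}\le C\|w\|^2_{L^2(d<-\Lambda h)}+C\Lambda^2\int_{|d|<2\Lambda h}|h\nabla d\cdot\nabla w|^2dx,$$
with $C$ independent of $\Lambda$. The last integral tends to zero by \eqref{layer}. As $\Lambda$ is arbitrary, we conclude that
\begin{equation}\label{outside}
\|w\|_{L^2(d<2h)}\to0 .
\end{equation}

\emph{Step 4.} Let $\eta_h=\eta(d/h)$. The function $\eta_hw$ is bounded in $\|\cdot\|_1$, and it tends to zero in $L^2$ by \eqref{outside}. Hence $\|\eta_hw\|_s\to0$. Since $u-(1-\eta_h)w\in\widetilde H^s(\Omega)$,
$$\langle g,R(P)g\rangle=\langle g,u-w\rangle=h\langle f,u-(1-\eta_h)w\rangle-\langle g,\eta_hw\rangle\longrightarrow0 .\qedhere$$
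\end{proof}
\noindent
Put $u_0=\chi(hD)u$. The functions $u-u_0$, $w-u_0$ and $(P-1)u_0$ are obtained from $g$ by the respective Fourier multipliers
$$\frac{1-\chi}{\zeta^s-1},\qquad\frac{1-\chi}{s(\zeta-1)}-\chi R,\qquad\frac{\chi}{s\,m},$$
where $\zeta=|h\xi|^2$ and $\chi=\chi(h\xi)$. Therefore $\|g\|_{-s}\to0$ implies
\begin{equation}\label{reduce}
\|\bu-(u_0,0)\|_\Hs+\|u-u_0\|+\|(P-1)u_0\|\to0 .
\end{equation}

\section{Semiclassical Measures and the Condition at the Boundary}\label{s3}
We write $\Op(a)=a(x,hD)$, and refer to \cite[Chapters 4 and 5]{Zw} for the semiclassical calculus. After passing to a subsequence, a quasimode has a positive measure $\mu$ and a complex measure $\mu'\ll\mu$ such that
$$\langle\Op(a)u,u\rangle\to\int a\,d\mu,\qquad\langle\Op(a)f,u\rangle\to\int a\,d\mu',\qquad a\in C_c^\infty(\R^{2n}).$$
By \eqref{reduce}, $\mu$ is a probability measure on $\Ob\times\Sp$. By \eqref{layer} and \eqref{reduce},
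\begin{equation}\label{glancing}
\xi\cdot\nu(x)=0\quad\text{for $\mu$-a.e. }(x,\xi)\in\partial\Omega\times\Sp .
\end{equation}
For real smooth $a$ we define
$$L(a)=s\int\xi\cdot\nabla_xa\,d\mu-\im\int a\,d\mu' .$$
This functional is continuous in $C^1(\Ob\times\Sp)$.

\subsection{Two relations for the measure}
\begin{lemma}\label{relations}
Suppose that $s\ge1/2$ or that the quasimode is real-valued.
\begin{itemize}
\item[(i)] $L(\varphi)=0$ for every real $\varphi=\varphi(x)\in C_c^\infty(\R^n)$.
\item[(ii)] Let $b=\sum_jc_je^{iX_j(x)\cdot\xi}$ be a finite sum, with $c_j\in\mathbb C$ and $X_j$ tangent. If $Y\cdot\nu\ge0$ on $\partial\Omega$, then $L(|b|^2\,Y\cdot\xi)\le0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By \eqref{weak} and \eqref{system},
$$h\im\langle f,\varphi u\rangle=\im\langle g,\varphi u\rangle=sh\im\int(h\nabla w\cdot\nabla\varphi)\,\bar w\,dx+\im\langle g,\varphi R(P)g\rangle .$$
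In view of \eqref{reduce}, it suffices to show that the last term is $o(h)$. It vanishes if $u$ is real.

If $s\ge1/2$, put $r(\xi)=R(|\xi|^2)$. From \eqref{symbol} we have $|\nabla r|\le C|\xi|^{2s-1}$ for $|\xi|\le1$, and $|\nabla r|\le2r$ for $|\xi|\ge1$. Thus $|\nabla r|\le C\langle\xi\rangle^{-2s}$, and Peetre's inequality gives
$$|r(h\xi)-r(h\xi')|\le Ch\langle\xi-\xi'\rangle^{3}\langle h\xi\rangle^{-s}\langle h\xi'\rangle^{-s}.$$
Young's inequality on the Fourier side now yields
$$2|\im\langle g,\varphi R(P)g\rangle|=|\langle g,[\varphi,R(P)]g\rangle|\le Ch\|g\|_{-s}^2=o(h).$$

(ii) We prove the equivalent statement that $L(|b|^2Y\cdot\xi)\ge0$ when $Y\cdot\nu\le0$. Put $T_j=T_h^{X_j}$ and $B=\sum c_jT_j$. Let $a$ have bounded derivatives and compact support in $\xi$. If $\Phi$ is the flow of $X_j$ at time $h$, then $T_j\Op(a)$ has the exact symbol $e^{i(\Phi(x)-x)\cdot\xi/h}a(\Phi(x),\xi)$. Also, the adjoint of $T_j$ is $T_j^{-1}$ multiplied by a Jacobian $1+O(h)$. Hence
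\begin{equation}\label{shift}
T_j\Op(a)=\Op(e^{iX_j\cdot\xi}a)+O(h),\qquad B^*\Op(a)=\Op(\bar ba)+O(h).
\end{equation}
These hold in the operator norm of $L^2$, and the first also holds from $L^2$ to the norm $\|\cdot\|_1$.

For admissible $\bz$, \eqref{deform}, Lemma \ref{local} and \eqref{reduce} give
\begin{align*}
Q(T_j\bu,\bz)&=Q(\bu,T_j^{-1}\bz)+hQ_{X_j}(\bu,T_j^{-1}\bz)+O(h^2)\|\bz\|_\Hs\\
&=h\langle T_jf,\Sigma\bz\rangle+hQ_{X_j}\big((u_0,0),T_j^{-1}\bz\big)+o(h)\|\bz\|_\Hs .
\end{align*}
On the first component, $Q_X$ is the form of a semiclassical differential operator with principal symbol
$$2s\,\xi\cdot\nabla_x(X\cdot\xi)-s(\dv X)(|\xi|^2-1).$$
The second term is negligible on $u_0$, by \eqref{reduce}. Summing over $j$ and using \eqref{shift}, we find that $\by=B\bu$ satisfies the hypothesis of Lemma \ref{onesided} with
$$F=Bf,\qquad F'=-2is\Op(\chi\,\xi\cdot\nabla_xb)u .$$
Furthermore, $\by=(\Op(\chi b)u,0)+o(1)$ in $\Hs$. For each $M\ge1$ it follows that
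\begin{align*}
Q_Y(\by,\by)&\to2s\int|b|^2\,\xi\cdot\nabla_x(Y\cdot\xi)\,d\mu,\\
2\re\langle\chi_MF,hY\cdot\nabla\Sigma\by\rangle&\to2\im\int|b|^2\,Y\cdot\xi\,d\mu',\\
2\re\langle\chi_MF',hY\cdot\nabla y\rangle&\to-2s\int(\xi\cdot\nabla_x|b|^2)\,Y\cdot\xi\,d\mu .
\end{align*}
Lemma \ref{onesided} therefore gives $2L(|b|^2Y\cdot\xi)\ge-CM^{-s}$. Let $M\to\infty$.
\end{proof}

\subsection{The reflection inequality}
For $x\in\partial\Omega$ and $\xi'\perp\nu(x)$ with $|\xi'|\le1$, put $\xi^\pm=\xi'\pm\sqrt{1-|\xi'|^2}\,\nu(x)$. A specular reflection replaces $\xi^-$ by $\xi^+$.

\begin{proposition}\label{reflection}
Under the hypothesis of Lemma \ref{relations}, $L(a)\le0$ for every real $a\in C^\infty(\R^{2n})$ such that $a(x,\xi^+)\ge a(x,\xi^-)$ over $\partial\Omega$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $\mathcal B$ be the closure in $C^1(\Ob\times\Sp)$ of the sums $b$ in Lemma \ref{relations}(ii). It is an algebra. It contains $1$, and it contains $X\cdot\xi=\lim_{t\to0}(e^{itX\cdot\xi}-1)/(it)$ for tangent $X$. The inequality in (ii) extends to all $b\in\mathcal B$.

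If $Y$ is tangent, we apply that inequality to $\pm Y$ and $1\pm b$. This gives $L(b\,Y\cdot\xi)=0$ for real $b\in\mathcal B$. Together with (i), it shows that $L$ vanishes on all polynomials, with real coefficients smooth in $x$, in the functions $X\cdot\xi$ with $X$ tangent.

Define $\Xi=(X_1\cdot\xi,\dots,X_n\cdot\xi)$, where $X_j=\psi\,(\nabla x_j-\partial_jd\,\nabla d)$. These fields are tangent, and over $\partial\Omega$ the vector $\Xi$ is the tangential part $\xi'$ of $\xi$. Polynomial approximation gives
\begin{equation}\label{even}
L\big(p(x,\Xi)\big)=0\qquad\text{for real }p\in C^\infty(\R^{2n}).
\end{equation}
Now suppose $p>0$. The function $b=(p(x,\Xi)/p(x,0))^{1/2}$ is a $C^1$ limit of polynomials in $\Xi$ with constant term $1$ and coefficients smooth in $x$. These polynomials lie in $\mathcal B$, since the coefficients can be absorbed into the tangent fields. So $b\in\mathcal B$, and the choice $Y=p(x,0)\psi\nabla d$ gives
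\begin{equation}\label{odd}
L\big(p(x,\Xi)\,\psi\nabla d\cdot\xi\big)\le0\qquad\text{for positive }p\in C^\infty(\R^{2n}).
\end{equation}

\emph{Step 2.} We claim that $L(a)=0$ if $a$ vanishes on $\partial\Omega\times\Sp$. Every field supported in $\Omega$ is tangent. By Step 1 and polynomial approximation, $L$ therefore vanishes on symbols whose support in $x$ is a compact subset of $\Omega$. Hence $L(a)=L(\eta(d/\epsilon)a)$.

Since $a=O(d)$, the functions $\eta(d/\epsilon)a$ tend to zero uniformly on $\Ob\times\Sp$. The functions $\xi\cdot\nabla_x(\eta(d/\epsilon)a)$ are bounded there, and they converge pointwise to $1_{\partial\Omega}(\xi\cdot\nu)\partial_\nu a$. This limit vanishes $\mu$-a.e. by \eqref{glancing}, and the claim follows.

\emph{Step 3.} Let $a$ be as in the statement, and put
$$a_1(x,\xi')=\frac{a(x,\xi^+)-a(x,\xi^-)}{2\sqrt{1-|\xi'|^2}} .$$
This is the mean of $\nu\cdot\nabla_\xi a$ over the segment $[\xi^-,\xi^+]$. We add a small positive multiple of $\nabla d\cdot\xi$ to $a$, and then approximate in $C^1(\Ob\times\{|\xi|\le1\})$. In this way we may assume that $a$ is a polynomial in $\xi$ and that $a_1>0$ for $|\xi'|\le1$.

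On $\partial\Omega\times\Sp$, the relation $(\xi\cdot\nu)^2=1-|\xi'|^2$ gives $a=a_0(x,\xi')+a_1(x,\xi')\,\xi\cdot\nu$, with $a_0,a_1$ polynomial in $\xi'$. Extend $a_0,a_1$ from the compact set $\{x\in\partial\Omega,\ \xi'\perp\nu,\ |\xi'|\le1\}$ to smooth functions $p_0,p_1$ on $\R^{2n}$ with $p_1>0$. By Step 2, \eqref{even} and \eqref{odd},
$$L(a)=L\big(p_0(x,\Xi)\big)+L\big(p_1(x,\Xi)\,\psi\nabla d\cdot\xi\big)\le0 .\qedhere$$
\end{proof}

\subsection{Propagation along rays}
We describe billiard trajectories through the reaction force of the wall, as in \cite{Sch}.

\begin{definition}
A \emph{ray} is a Lipschitz curve $x:[0,T]\to\Ob$ such that $|\dot x|=1$ a.e. and $\ddot x=\nu(x)\lambda$ on $(0,T)$, for a nonnegative Radon measure $\lambda$ carried by $\{t:x(t)\in\partial\Omega\}$. The set of rays is denoted by $\mathcal R_T$. We say that $\omega$ satisfies \emph{GCC in time $T$} if every ray in $\mathcal R_T$ meets $\omega$.
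\end{definition}
\noindent
Lemma \ref{rays} shows that $\mathcal R_T$ is compact, and that every ray is a generalized geodesic in the sense of \cite{MS}. Thus the usual form of GCC implies the one above. The time that a ray spends in the relatively open set $\omega$ is a lower semicontinuous function of the ray. Under GCC in time $T$ we therefore have
\begin{equation}\label{c0}
c_0:=\min_{x\in\mathcal R_T}|\{t:x(t)\in\omega\}|>0 .
\end{equation}

\begin{theorem}\label{propagation}
Let $u$ be a quasimode, and assume one of the following.
\begin{itemize}
\item[(a)] $0<s<1$, $u$ is real, and $\|f\|\to0$. In this case put $u(t)=u$.
\item[(b)] $1/2\le s<1$. In this case put $u(t)=\exp\big(-it(h^{2s}A-1)/(2sh)\big)u$.
\end{itemize}
Along a subsequence, $u(t)$ has a semiclassical measure $\mu_t$ for every $t\in\R$. For each $T>0$ there is a probability measure on $\mathcal R_T$ under which $(x(t),\dot x(t+))$ has law $\mu_t$ for all $0\le t<T$.
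\end{theorem}
\begin{proof}
In case (b), each $u(t)$ is a quasimode, with $\|f(t)\|=\|f\|$ and $\partial_tu=-if(t)/(2s)$. In both cases $u(t)$ is thus uniformly Lipschitz in $t$. By the Arzel\`a--Ascoli theorem, the measures $\mu_t$ exist along one subsequence and are weakly continuous in $t$.

Let $a\in C_c^\infty(\R^{1+2n})$ be real, with $\nu\cdot\nabla_\xi a\ge0$ for $x\in\partial\Omega$, $|\xi|\le1$. By Lemma \ref{superposition}, it suffices to prove that
\begin{equation}\label{transport}
\int_\R\int(\partial_ta+\xi\cdot\nabla_xa)\,d\mu_t\,dt\le0 .
\end{equation}
In case (a) this follows from Proposition \ref{reflection}, since $\mu'=0$. In case (b),
$$\frac{d}{dt}\langle\Op(a)u,u\rangle=\langle\Op(\partial_ta)u,u\rangle+\frac1s\im\langle\Op(a)f,u\rangle+O(h),$$
and the left side has integral zero. So the left side of \eqref{transport} is the limit of
$$\int_\R\Big[\re\langle\Op(\xi\cdot\nabla_xa)u,u\rangle-\frac1s\im\langle\Op(a)f,u\rangle\Big]dt .$$
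The integrand is uniformly bounded and compactly supported in $t$. For each $t$ its upper limit is at most zero, by Proposition \ref{reflection}. Fatou's lemma gives \eqref{transport}.
\end{proof}

\section{Control and Equidistribution}\label{s4}
We use the following unique continuation theorem \cite[Theorem 1.2]{GSU}: if $v\in L^2(\R^n)$, and both $v$ and $(-\Delta)^sv$ vanish in a nonempty open set, then $v=0$. In particular, no eigenfunction of $A$ vanishes on $\omega$.

\subsection{The resolvent estimate}
\begin{theorem}\label{resolvent}
Let $0<s<1$, and let $\omega$ satisfy GCC in some time. Then
\begin{equation}\label{hautus}
\|u\|\le C\Big(k^{1-2s}\|(A-k^{2s})u\|+\|u\|_{L^2(\omega)}\Big),\qquad k\ge1,\ u\in D(A).
\end{equation}
In particular, the $L^2(\omega)$ norms of the normalized eigenfunctions of $A$ have a positive lower bound.
\end{theorem}
\begin{proof}
Since $A$ commutes with complex conjugation, it suffices to consider real $u$. If \eqref{hautus} fails, there is a sequence of real $u$ with $\|u\|=1$ for which the expression in parentheses tends to zero.

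If $k$ stays bounded, compactness of the resolvent produces an eigenfunction that vanishes on $\omega$, which is impossible. If $k\to\infty$, put $h=1/k$. Then $u$ is a quasimode with $\|f\|\to0$, and its measure satisfies $\mu(\omega\times\Sp)=0$. But Theorem \ref{propagation}(a) and \eqref{c0} give $T\mu(\omega\times\Sp)\ge c_0$, where $T$ is the control time.
\end{proof}

\subsection{Exact controllability}
\begin{theorem}\label{main}
Let $\Omega$ be smooth and bounded, and let $\omega\subset\Ob$ be nonempty and relatively open.
\begin{itemize}
\item[(i)] Let $1/2<s<1$. If $\omega$ satisfies GCC in some time, then \eqref{control} is exactly controllable in every time $T>0$.
\item[(ii)] Let $s=1/2$. If $\omega$ satisfies GCC in time $T$, then \eqref{control} is exactly controllable in time $T$. Conversely, if it is exactly controllable in time $T$, then for every $(x_0,\xi_0)\in\Omega\times\Sp$ some ray in $\mathcal R_T$ with $x(0)=x_0$, $\dot x(0+)=\xi_0$ meets $\overline\omega$.
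\item[(iii)] Let $0<s<1/2$. If $\Omega\setminus\overline\omega\ne\emptyset$, then \eqref{control} is not exactly controllable in any time.
\end{itemize}
\end{theorem}
\begin{proof}
Put $G=\int_0^Te^{itA}1_\omega e^{-itA}dt$. Then \eqref{obs} says that the nonnegative operator $G$ is invertible. For sufficiency we reduce to wave packets, as in \cite{BZ,RTTT}.

\emph{Step 1.} There is $c>0$ with the following property. For every $M\ge1$ there is $\lambda_M$ such that
\begin{equation}\label{packet}
\langle Gu,u\rangle\ge c\|u\|^2\quad\text{if }\lambda\ge\lambda_M\text{ and }u=1_{[\lambda-M,\lambda+M]}(A)u .
\end{equation}
For $s>1/2$, apply \eqref{hautus} to $e^{-itA}u$ with $k^{2s}=\lambda$. The first term on the right is at most $CMk^{1-2s}\|u\|$, and it can be absorbed for large $\lambda$.

For $s=1/2$, any sequence of such $u$ with $\|u\|=1$ and $h=1/\lambda\to0$ is a quasimode. The function $u(t)$ of Theorem \ref{propagation}(b) is $e^{it\lambda}e^{-itA}u$. Along a subsequence, that theorem and \eqref{c0} give
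$$\liminf\langle Gu,u\rangle\ge\int_0^T\mu_t(\omega\times\Sp)\,dt\ge c_0 .$$
So \eqref{packet} holds with $c=c_0/2$.

\emph{Step 2.} Take a real $\theta\in C_c^\infty(-1,1)$ with $\int\theta^2=1$. Put $\theta_\lambda=\theta((A-\lambda)/M)$ and $\gamma=|\hat\theta|^2/2\pi$, so that $\int\gamma=1$. Comparing matrix entries in an eigenbasis of $A$, we find
$$\int_\R\theta_\lambda G\theta_\lambda\,\frac{d\lambda}M=\int_\R\gamma(t)\,e^{itA/M}Ge^{-itA/M}dt .$$
Since $\|e^{i\tau A}Ge^{-i\tau A}-G\|\le2|\tau|$, the right side differs from $G$ by at most $C/M$ in norm. Fix $M$ with $C/M\le c/2$. By \eqref{packet}, $\langle Gu,u\rangle\ge\frac c2\|u\|^2$ whenever $u=1_{(\lambda_M+M,\infty)}(A)u$. These $u$ form a subspace of finite codimension. Hence $G$ is invertible as soon as it is injective.

If $Gu=0$, then $1_\omega e^{-itA}u=0$ for $0\le t\le T$. This function of $t$ is continuous for $\im t\le0$ and holomorphic for $\im t<0$, so it vanishes identically. Averaging against $e^{it\lambda}$ over long time intervals, we see that every spectral component of $u$ vanishes on $\omega$. Therefore $u=0$. This proves (i) and the first part of (ii).

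\emph{Step 3.} Let $u=e^{ikx\cdot\xi_0}\varphi$, with $\varphi\in C_c^\infty(\Omega)$, $\|\varphi\|=1$ and $|\xi_0|=1$. The Fourier transform shows that $\|(A-k^{2s})u\|\le Ck^{2s-1}$. If $s<1/2$, it follows that $e^{-itA}u-e^{-itk^{2s}}u\to0$ uniformly on $[0,T]$ as $k\to\infty$. Taking $\varphi$ supported outside $\overline\omega$ proves (iii).

Now let $s=1/2$, and suppose that no ray issued from $(x_0,\xi_0)$ meets $\overline\omega$. By compactness of $\mathcal R_T$, the same is true for all initial data $(x,\xi_0)$ with $x$ in a small ball around $x_0$. Take $\varphi$ supported in this ball. Then $u$ is a quasimode with $h=1/k$ and $\mu_0=|\varphi|^2dx\otimes\delta_{\xi_0}$. Theorem \ref{propagation}(b) gives $\mu_t(\overline\omega\times\Sp)=0$ for $0\le t<T$. So $\langle Gu,u\rangle\to0$ along a subsequence, and \eqref{obs} fails.
\end{proof}

\subsection{Quantum ergodicity}
The standard ergodic billiards, such as the stadium \cite{Bun}, are only piecewise smooth. In this subsection we therefore let $\partial\Omega$ be smooth outside a closed subset $\Gamma$ of zero $(n-1)$-dimensional measure. Let $\ell$ be the normalized Liouville measure on $\Omega\times\Sp$. We say that the billiard is \emph{ergodic} if two conditions hold. First, $\ell$-almost every orbit has locally finitely many reflections, all transversal and outside $\Gamma$. Second, the resulting flow $\Phi_t$, which preserves $\ell$, is ergodic.

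\begin{theorem}\label{QE}
Let $0<s<1$, and suppose that the billiard in $\Omega$ is ergodic. Let $(\phi_j)$ be a real orthonormal basis with $A\phi_j=k_j^{2s}\phi_j$ and $k_1\le k_2\le\cdots$. Along a subsequence of density one,
$$W_j(a):=\langle a(x,k_j^{-1}D)\phi_j,\phi_j\rangle\longrightarrow\int a\,d\ell\qquad\text{for all }a\in C_c^\infty(\R^{2n}).$$
\end{theorem}
\begin{proof}
The Weyl law for balls \cite{BlG} and domain monotonicity give $\#\{j:k_j\le k\}\asymp k^n$.

\emph{Step 1.} Let $\Omega_\delta$ be the $\delta$-neighborhood of $\partial\Omega$. For $k_j\le k$ we have $\|(1-\chi(D/Mk))\phi_j\|\le CM^{-s}$. The squared Hilbert--Schmidt norm of $1_{\Omega_\delta}\chi(D/Mk)$ is at most $CM^nk^n|\Omega_\delta|$. So the mean of $\|\phi_j\|^2_{L^2(\Omega_\delta)}$ over $k_j\le k$ is at most $C(M^{-2s}+M^n|\Omega_\delta|)$. It follows that, with $\delta_j=k_j^{-1/2}$, we have $\|\phi_j\|_{L^2(\Omega_{\delta_j})}\to0$ along a subsequence of density one. We discard the other indices.

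Take $u=\phi_j$ and $h=1/k_j$. Since $K\in L^1$, \eqref{outside} holds with $d$ replaced by the distance to $\R^n\setminus\Omega$. Step 4 of Proposition \ref{small} then gives $\|g\|_{-s}\to0$, and so \eqref{reduce} holds. The proofs of Lemmas \ref{onesided} and \ref{relations} now apply to all vector fields that vanish near $\Gamma$.

\emph{Step 2.} By a diagonal argument, it suffices to show that
$$J=\Big\{j:\re W_j(a_0)\ge\int a_0\,d\ell+\epsilon\Big\}$$
has density zero, for each real $a_0$ and each $\epsilon>0$. Suppose it does not. Then $J_k=\{j\in J:k\le k_j\le2k\}$ has at least $ck^n$ elements along a sequence $k\to\infty$. Let $\bar\mu$ be a limit of the means of $W_j$ over $J_k$. Every limit of the $W_j$ is a probability measure on $\Ob\times\Sp$ that satisfies the linear relations of Lemma \ref{relations}, with $\mu'=0$ and fields vanishing near $\Gamma$. The same is therefore true of $\bar\mu$.

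Let $a$ be smooth, compactly supported in $x$, and homogeneous of degree zero in $\xi$. Let $\tilde\chi\in C_c^\infty(\R^n\setminus0)$ equal $1$ for $1/2\le|\xi|\le3$. Uniformly for $j\in J_k$,
$$\|(a\tilde\chi)(x,D/k)\phi_j\|^2=W_j(|a|^2\tilde\chi)+o(1).$$
The Hilbert--Schmidt bound then gives $\int|a|^2d\bar\mu\le C\int_{\R^n\times\Sp}|a|^2$. Thus $\bar\mu\ll\ell$, and in particular $\bar\mu$ satisfies \eqref{glancing}.

\emph{Step 3.} Fix $T>0$. Consider the points of $\Omega\times\Sp$ whose orbit over $[0,T]$ ends in $\Omega$ after finitely many transversal reflections outside $\Gamma$. They form an open set of full measure. Let $a$ be real, smooth and compactly supported in this set, and put $a_t=a\circ\Phi_{-t}$ for $0\le t\le T$.

The function $a_t$ is smooth up to the boundary and solves $\partial_ta_t+\xi\cdot\nabla_xa_t=0$. It satisfies $a_t(x,\xi^+)=a_t(x,\xi^-)$, and it vanishes near $\Gamma$ and near the tangent directions of $\partial\Omega$. Over $\partial\Omega$ it is therefore a smooth function of $(x,\xi')$. We apply \eqref{even} and Step 2 of Proposition \ref{reflection}, with $\psi$ supported away from $\Gamma$, and obtain $\int\xi\cdot\nabla_xa_t\,d\bar\mu=0$. Hence $\int a_t\,d\bar\mu$ is constant.

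So $\bar\mu$ is invariant and absolutely continuous, and ergodicity gives $\bar\mu=\ell$. This contradicts $\int a_0\,d\bar\mu\ge\int a_0\,d\ell+\epsilon$.
\end{proof}

\begin{remark}
Theorem \ref{main} assumes a smooth boundary, whereas the multiplier argument of \cite{Biccari} covers $C^{1,1}$ domains for its smaller class of control regions. We do not know the minimal regularity under which GCC suffices. We have also not treated observation of the trace $u/d^s$ on a part of $\partial\Omega$.
\end{remark}

\section{Appendices}
Put $\tilde\nu=\psi\nabla d/(1+d^2)$. This smooth field equals $\nu$ on $\partial\Omega$ and has length less than $1$ elsewhere. Let $\mathcal E=C([0,T];\R^n)\times L^1(0,T;\R^n)$. We identify a ray with the pair $(x,\dot x)\in\mathcal E$.

Both lemmas below use the following observation. Suppose that $(x_m,\xi_m)\to(x,\xi)$ in $\mathcal E$, that
\begin{equation}\label{closure}
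\sup_m\int_0^T|d\xi_m|<\infty,\qquad\text{and that}\qquad\int_0^T\big(|d\xi_m|-\tilde\nu(x_m)\cdot d\xi_m\big)\to0 .
\end{equation}
Then $d\xi=\nu(x)\lambda$ for a nonnegative measure $\lambda$ carried by $\{t:x(t)\in\partial\Omega\}$. Indeed, a weak limit $\lambda$ of $|d\xi_m|$ on $(0,T)$ satisfies $|d\xi|\le\lambda=\tilde\nu(x)\cdot d\xi$. This forces $d\xi=\tilde\nu(x)\lambda$, with $|\tilde\nu(x)|=1$ $\lambda$-a.e.

\subsection{Properties of rays}
\begin{lemma}\label{rays}
The set $\mathcal R_T$ is compact in $\mathcal E$. Every ray is the projection of a generalized bicharacteristic in the sense of \cite{MS}; see also \cite[Section 24.3]{Ho}.
\end{lemma}
\begin{proof}
For a ray, integration by parts gives $\int|d\dot x|=\int\tilde\nu(x)\cdot d\dot x\le2+CT$. Compactness follows from the Arzel\`a--Ascoli theorem, Helly's theorem and \eqref{closure}.

Rays are straight in $\Omega$. Suppose that $x(t_0)\in\partial\Omega$. Near $t_0$ put
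$$r=d(x),\qquad p=\dot x-\dot r\,\nabla d(x),\qquad\kappa=\nabla^2d(x)\,\dot x\cdot\dot x .$$
Then $\ddot r=\kappa+\lambda$ and $\dot p=-\kappa\nabla d-\dot r\,\nabla^2d\,\dot x$. Thus $p$ and $\dot r^2=1-|p|^2$ are Lipschitz, and $\frac d{dt}\dot r^2=2\dot r\kappa$.

If $|p(t_0)|<1$, the ray has an isolated specular reflection at $t_0$. If $|p(t_0)|=1$, then $\dot x$ and $\kappa$ are continuous at $t_0$, and there are two cases. When $\kappa(t_0)>0$, the function $r$ is strictly convex near $t_0$. The contact is then isolated, and the ray is straight. When $\kappa(t_0)\le0$, the function $e=\dot r^2-2\kappa(t_0)r\ge\dot r^2$ vanishes at $t_0$ and satisfies $|\dot e|\le2|\kappa-\kappa(t_0)|\sqrt e$. Hence $\dot r=o(t-t_0)$, and $\dot x$ has derivative $-\kappa\nu$ at $t_0$. This is the acceleration of a geodesic of $\partial\Omega$.

These three alternatives are the conditions that define a generalized bicharacteristic at hyperbolic, diffractive and remaining glancing points.
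\end{proof}

\subsection{A superposition principle}
\begin{lemma}\label{superposition}
Let $(\mu_t)_{t\in\R}$ be a weakly continuous family of probability measures on $\Ob\times\Sp$. Suppose that \eqref{transport} holds for every real $a\in C_c^\infty(\R^{1+2n})$ such that $\nu\cdot\nabla_\xi a\ge0$ on $Z=\R\times\partial\Omega\times\{|\xi|\le1\}$. Then there is a probability measure on $\mathcal R_T$ under which $(x(t),\dot x(t+))$ has law $\mu_t$ for all $0\le t<T$.
\end{lemma}
\begin{proof}
Write $\mu=\mu_t\,dt$. By hypothesis,
$$\nu\cdot\nabla_\xi a\big|_Z\longmapsto-\int(\partial_ta+\xi\cdot\nabla_xa)\,d\mu$$
is a well-defined positive functional on a subspace of $C_c(Z)$. This subspace contains every $\vartheta\in C_c^\infty(\R_t)$, as we see by taking $a=\vartheta(t)\nabla d\cdot\xi$ with a cutoff in $\xi$. Every element of $C_c(Z)$ is therefore majorized by an element of the subspace. By the Hahn--Banach and Riesz theorems, the functional is given by a nonnegative Radon measure $\beta$ on $Z$. In other words,
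$$\partial_t\mu+\dv_x(\xi\mu)+\dv_\xi(\nu\beta)=0\quad\text{in }\R^{1+2n}.$$

Let $\varrho_\epsilon$ be the product of a compactly supported mollifier in $t$ and a Gaussian in $(x,\xi)$, both of width $\epsilon$. The smooth positive probability densities $m_\epsilon(t)=(\mu*\varrho_\epsilon)(t)$ solve the continuity equation with velocity
$$V_\epsilon=\big((\xi\mu)*\varrho_\epsilon,\ (\nu\beta)*\varrho_\epsilon\big)/m_\epsilon .$$
This field is smooth, and $\int_0^T\!\int|V_\epsilon|m_\epsilon<\infty$. Under these two conditions, \cite[Proposition 8.1.8]{AGS} states that its flow exists on $[0,T]$ for almost every initial point and carries $m_\epsilon(0)$ to $m_\epsilon(t)$.

Let $(x_\epsilon,\xi_\epsilon)$ be the trajectory whose initial point has law $m_\epsilon(0)$. The formula for $V_\epsilon$ and the triangle inequality give $|\dot x_\epsilon|\le1$ and
$$\mathbb E\int_0^T|\dot\xi_\epsilon|\,dt\le C,\qquad\mathbb E\int_0^T\Big(|\dot x_\epsilon-\xi_\epsilon|+|\dot\xi_\epsilon|-\tilde\nu(x_\epsilon)\cdot\dot\xi_\epsilon\Big)dt\le C\epsilon .$$
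For the second bound we used that $1-\tilde\nu(x)\cdot\nu(x')\le C|x-x'|$ when $x'\in\partial\Omega$.

The laws of these trajectories are tight in $\mathcal E$. By Skorokhod's theorem we may assume that, along a subsequence, they converge almost surely to some $(x,\xi)$. By Fatou's lemma, almost surely there is a further subsequence on which \eqref{closure} holds and $\int|\dot x_\epsilon-\xi_\epsilon|\,dt\to0$. Hence $\dot x=\xi$ and $\ddot x=\nu(x)\lambda$, with $\lambda\ge0$ carried by the times of contact with $\partial\Omega$.

For bounded continuous $a$, passing to the limit gives
$$\mathbb E\int_0^Ta(t,x(t),\xi(t))\,dt=\int_0^T\!\int a\,d\mu_t\,dt .$$
So $(x(t),\dot x(t))$ has law $\mu_t$ for almost every $t$, and $x$ is almost surely a ray. Right continuity of $\dot x(t+)$ and continuity of $\mu_t$ extend the identity to every $t\in[0,T)$.
\end{proof}

\end{document}
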